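\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=28truemm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cX}{\mathcal X}\newcommand{\cL}{\mathcal L}\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cP}{\mathcal P}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}
\newcommand{\sF}{\mathscr F}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\CM}{CM}\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\vol}{vol}
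\DeclareMathOperator{\Aut}{Aut}

\title[CM minimization for K-stable varieties]{CM minimization holds for klt surfaces and fails in every higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Odaka conjectured that a K-stable special fiber strictly minimizes the CM degree among normal families with the same general fibers. Hattori proved this under stronger stability assumptions. For klt fibers we determine the dimensions in which K-stability alone suffices. The conjecture
\begin{itemize}
\item holds for all polarized klt log surfaces, and
\item fails in every dimension at least three, even for smooth families.
\end{itemize}
The main step, valid in any dimension, is that equality of CM degrees forces the filtration comparing the two families to come from finitely many divisorial valuations.
\end{abstract}
\maketitle

\section{Introduction}
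All varieties are defined over $\CC$.

\subsection{Uniqueness of K-stable limits}
A moduli space is separated when a family over a punctured curve has at most one limit in the class being parametrized. For K-stable Fano varieties this is a theorem of Blum and Xu \cite{BX}. For arbitrary polarizations it was announced in the preprint \cite{OT}, whose idea is to build a test configuration from two competing limits, but later work treats it as open. The difficulty is that two limits only give a filtration, whereas K-stability tests finitely generated filtrations. We show that this difficulty can be overcome in dimension two and in no higher dimension.

\subsection{The conjecture and the main theorems}
Let $C$ be a smooth projective curve, $0\in C$ a point and $C^\circ=C\setminus\{0\}$. Uniqueness of limits would follow from the next statement.

\begin{conj}[Odaka, see {\cite[Conjectures 1.1 and 3.3]{H}}]\label{conj}
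Let $(\cX,\cD,\cL)\to C$ be a $\QQ$-Gorenstein polarized family whose fiber $(X,\Delta,L)$ over $0$ is K-semistable. Let $(\cX',\cD',\cL')\to C$ be a polarized family, and let $f^\circ$ be an isomorphism between the two over $C^\circ$. Then
\[
\CM(\cX,\cD,\cL)\le\CM(\cX',\cD',\cL').
\]
If $(X,\Delta,L)$ is K-stable, equality holds only if $f^\circ$ extends to an isomorphism over $C$.
\end{conj}

The canonically polarized, Calabi--Yau and Fano cases are treated in \cite{WX,O2,BX,Xu}. Hattori \cite[Theorems 1.2 and 1.3]{H} proved the conjecture for cscK manifolds with discrete automorphism group and for specially K-stable pairs. Frey gave an equivariant version for extremal manifolds \cite{F1} and a converse for Fano varieties \cite{F2}. By Trusiani's solution of the uniform Yau--Tian--Donaldson conjecture \cite{Tr}, Hattori's first theorem now covers all uniformly K-stable manifolds.

For a general polarization, these results on the equality case all assume a uniform kind of stability. That is a real restriction, as Liu's counterexample to the non-uniform Yau--Tian--Donaldson conjecture indicates (see \cite{TZ}). Our first theorem removes it for surfaces.

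\begin{thm}[see \S\ref{s:surf}]\label{A}
Conjecture \ref{conj} holds if $(X,\Delta)$ is a klt surface pair.
\end{thm}

Hence K-stable klt surfaces are unique as limits and have finite automorphism groups (Corollary \ref{sep}). The proof rests on a description of the equality case in all dimensions. The Mabuchi invariant $M$ and divisorial filtrations are recalled in \S\ref{s:fil}.

\begin{thm}[see \S\ref{s:eq}]\label{B}
In the setting of Conjecture \ref{conj}, assume that $(X,\Delta)$ is klt and that $M\ge0$ on rational divisorial filtrations of $(X,L)$. Then the inequality holds. If it is an equality and $f^\circ$ does not extend, there is a nontrivial rational divisorial filtration with $M=0$.
\end{thm}

For smooth $X$ and $\Delta=0$, the assumption is just K-semistability, by \cite[Corollary A]{Tr}. The main point is the last sentence. It gives strict minimization as soon as $M>0$ on nontrivial rational divisorial filtrations, with no uniform bound. This condition is the non-uniform version of Li's K-stability for models \cite{Li}. From dimension three on, it cannot be weakened to K-stability.

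\begin{thm}[see \S\ref{s:ex}]\label{C}
For every $n\ge3$ there are two smooth polarized families of relative dimension $n$ over $\PP^1$ with the following properties. They are isomorphic over $\PP^1\setminus\{0\}$, they have the same CM degree, and their fibers over $0$ are non-isomorphic K-stable polarized manifolds.
\end{thm}

For $n=3$ the fibers are blow-ups of $\PP^1\times\PP^1\times B$ at four points, where $B$ is an elliptic curve. Curves are covered by \cite{H}, so for klt fibers Conjecture \ref{conj} is true exactly in dimensions $n\le2$. We do not settle the case of surfaces that are not klt.

\subsection{The ideas of the proofs}
We start from the filtration $\sF$ attached to two families in \cite[\S5]{BX} and \cite[Theorem 3.5]{H}. As in \cite{BX}, multiplier ideals compare log discrepancies on $\cX$ and on $X$. We show that the difference of CM degrees bounds the sum of two terms: $M(\sF)$, and a defect measuring how far $\sF$ is from its homogenization. If the defect vanishes, the Monge--Amp\`ere measure of $\sF$ lives on integer-valued valuations of bounded log discrepancy. Compactness then reduces these to finitely many.

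On a surface, a divisorial filtration is a path of Zariski decompositions. It is finitely generated if the positive parts are semiample. A perturbation argument, in the spirit of Odaka's theorem on singularities \cite{O1}, shows that their null curves contract to rational singularities. Artin's criterion then applies. At the end of the path, semiampleness is supplied by the second family.

The examples are modelled on Zariski's nef and big divisor that restricts to a non-torsion class on an elliptic curve \cite{Z}. We bound Donaldson--Futaki invariants by a functional on convex functions similar to Donaldson's \cite{Do}. For this we pass to initial terms, as in \cite{CS}, and use concave transforms \cite{BC}. The functional vanishes only on certain affine functions, and none of the nonconstant ones comes from a test configuration.

\subsection{Plan of the paper}
In \S\ref{s:pre} we collect the facts on filtrations that we cite, and prove a formula for twisted weights. In \S\ref{s:two} we prove the basic inequality. Theorems \ref{B}, \ref{A} and \ref{C} are proved in \S\ref{s:eq}, \S\ref{s:surf} and \S\ref{s:ex}. The last of these is independent of the other two.

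\section{Preliminaries}\label{s:pre}
We write line bundles additively and usually omit pullbacks.

\subsection{CM degrees and K-stability}
We follow \cite[Definition 3.1]{H}. A \emph{polarized family} consists of a normal variety $\cX$, flat and projective over $C$ with connected $n$-dimensional fibers, an effective horizontal $\QQ$-divisor $\cD$, and a relatively ample $\QQ$-line bundle $\cL$. It is \emph{$\QQ$-Gorenstein} if $K_\cX+\cD$ is $\QQ$-Cartier. Put $V=L^n$ and $\bar S=-nV^{-1}(K_X+\Delta)\cdot L^{n-1}$, computed on a general fiber. Then
\[
\CM(\cX,\cD,\cL)=\frac1V\Bigl((K_{\cX/C}+\cD)\cdot\cL^n+\frac{\bar S}{n+1}\cL^{n+1}\Bigr).
\]
The invariant $\DF$ of a normal ample test configuration is the CM degree of its compactification over $\PP^1$. A polarized pair is \emph{K-semistable} if $\DF\ge0$ for all such test configurations. It is \emph{K-stable} if moreover $\DF=0$ only for trivial ones.

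\subsection{Filtrations and the Mabuchi invariant}\label{s:fil}
The references here are \cite{BHJ,BJ1,BJ2}. Let $(X,\Delta)$ be klt, let $L$ be very ample, and put $R_m=H^0(X,mL)$.

A \emph{norm} on a finite-dimensional vector space is the order function $\chi$ of a decreasing $\RR$-filtration. Any two norms have a common adapted basis. The \emph{total weight} of $\chi$ is the sum of its values on an adapted basis. A \emph{filtration} $\sF$ of $(X,L)$ is a decreasing, multiplicative, linearly bounded $\ZZ$-filtration of $\bigoplus R_m$. We write $\chi_\sF$ for its norm and $w_\sF(m)$ for its total weight on $R_m$. After a shift we may assume $\chi_\sF\ge m$ on $R_m$.

Fix a resolution $W\to X$ and write $K_X+\Delta=K_W+\Delta_W$. Let $W^{\rm an}$ be the compact space of semivaluations on $W$ that are trivial on $\CC$. A \emph{divisorial valuation} is $q\ord_E$ with $q\in\QQ_{\ge0}$, so the trivial valuation is included. The log discrepancies $A=A_{(X,\Delta)}$ and $A_W$ are lower semicontinuous (lsc) functions $W^{\rm an}\to[0,\infty]$. They are infinite outside the set of valuations, and $A(v)=A_W(v)-v(\Delta_W)$ on it.

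A \emph{model} is a normal $\mathbb G_m$-equivariant projective modification $Y$ of $W\times\PP^1$ along $\{t=0\}$. A $\QQ$-Cartier divisor supported on $Y_0$ is identified with a continuous function $h$ on $W^{\rm an}$. Such functions are called \emph{PL}, and they are dense in $C^0(W^{\rm an})$. For a divisor $G$ on $W$,
\begin{equation}\label{dict}
H^0(Y,G+h)=\bigoplus_{\lambda\in\ZZ_{\ge0}}t^{-\lambda}\{s\in H^0(W,G): v(s)+h(v)\ge\lambda\text{ for all }v\}.
\end{equation}

A filtration defines PL functions
\[
\varphi_j(v)=\frac1j\max_{0\ne s\in R_j}\bigl(\chi_\sF(s)-v(s)\bigr)\ge1,
\]
where the maximum can be taken over an adapted basis. We let $j\to\infty$ along factorials. Then $\varphi_j$ increases to a bounded lsc function $\varphi$. The divisors $\cP_j=L+\varphi_j$ are semiample and big. For a $\QQ$-Cartier divisor $\cG$ on a model we put
\[
\cG\cdot\cP^n=\lim_j\cG\cdot\cP_j^n,\qquad
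\cP^{n+1}=\lim_j\cP_j^{n+1}=(n+1)!\lim_m\frac{w_\sF(m)}{m^{n+1}}.
\]
The \emph{Monge--Amp\`ere measure} of $\sF$ is the Radon probability measure $\mu$ with $V\int h\,d\mu=h\cdot\cP^n$ for PL functions $h$. The \emph{Mabuchi invariant} is
\[
M(\sF)=\int A\,d\mu+\frac1V\Bigl((K_X+\Delta)\cdot\cP^n+\frac{\bar S}{n+1}\cP^{n+1}\Bigr).
\]
It does not change under shifts.

\begin{de}
A filtration is \emph{divisorial} if
\[
\sF^\lambda R_m=\{s: v_i(s)+mc_i\ge\lambda\text{ for all }i\}
\]
for finitely many divisorial valuations $v_i$ and real numbers $c_i$. It is \emph{rational} if the $c_i$ can be taken rational, and \emph{trivial} if the trivial valuation alone suffices. Two filtrations $\sF\subset\sF'$ are \emph{equivalent} if they have the same $\cP^{n+1}$.
\end{de}

\begin{thm}[Boucksom--Jonsson, Boucksom--Hisamoto--Jonsson]\label{BJ}\leavevmode
\begin{enumerate}
\item Equivalent filtrations have the same $M$, and their functions $\varphi$ agree on divisorial valuations \cite[Theorems B and D]{BJ1}.
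\item The measure of a divisorial filtration is supported on the $v_i$ \cite[Theorem C]{BJ1}.
\item If $M\ge0$ on rational divisorial filtrations, then $M\ge0$ on all filtrations \cite[Theorem 5.8, Proposition 5.11]{BJ2}.
\item K-semistability (resp.\ K-stability) means that $M\ge0$ (resp.\ $M>0$) on nontrivial finitely generated rational divisorial filtrations \cite[Theorem 5.16, Proposition 8.2]{BHJ}.
\end{enumerate}
\end{thm}

\subsection{Twisted weights}
Let $G$ be a divisor on $W$, and let $h$ be an lsc function on $W^{\rm an}$ that is finite at the trivial valuation. Define a norm on $H^0(W,mL+G)$ by
\begin{equation}\label{norm}
\chi_{G,h}(s)=\inf_v\bigl(v(s)+h(v)+m\varphi(v)\bigr)=\lim_j\inf_v\bigl(v(s)+h(v)+m\varphi_j(v)\bigr).
\end{equation}
The second equality holds by compactness. Let $w_{G,h}(m)$ be the total weight. We abbreviate $\chi_\varphi=\chi_{0,0}$ and $w_\varphi=w_{0,0}$. Note that $\chi_\varphi\ge\chi_\sF$ and $\chi_\varphi(s^k)=k\chi_\varphi(s)$.

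The proof of the next lemma follows the restricted volume approach to differentiating the volume \cite{BFJ,LM}.

\begin{lem}\label{var}
If $h$ is continuous, then
\[
w_{G,h}(m)-w_\varphi(m)=\frac{m^n}{n!}\Bigl(G\cdot\cP^n+V\int h\,d\mu\Bigr)+o(m^n).
\]
\end{lem}

\begin{proof}
By uniform approximation we may take $h$ to be PL. The base change $t\mapsto t^e$ multiplies both sides by $e$. So we may assume that $G+h$ is an integral divisor on a smooth model $Y$. For a divisor $\cG$ on $Y$ and $0\le\alpha<1$, consider the increasing union of spaces of rational functions
\[
U_m^\alpha(\cG)=\bigcup_jH^0(m\cP_j+\cG+\alpha Y_0).
\]
For $x\ge0$, the number of integers in $[0,x+\alpha]$ has mean $x+1$ over $\alpha$. Hence \eqref{dict} and \eqref{norm} give, for large $m$,
\[
\int_0^1\dim U_m^\alpha(G+h)\,d\alpha=w_{G,h}(m)+h^0(W,mL+G).
\]
The last term is $\dim R_m+O(m^{n-1})$. Every divisor is linearly equivalent to a difference of very ample ones. It therefore suffices to prove, for any $\cG$ and any very ample $\cH$, that
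\begin{equation}\label{restr}
\dim U_m^\alpha(\cG)-\dim U_m^\alpha(\cG-\cH)=\frac{m^n}{n!}\cH\cdot\cP^n+o(m^n)
\end{equation}
uniformly in $\alpha$.

Choose $m_0$ and nonzero sections of the two divisors $m_0\cP_1\pm\cG-Y_0$. Then take $\cH$ very general in its linear system. The two sections do not vanish identically on $\cH$. The pullback of $\cH$ to a chosen model of each $\cP_j$ is prime and is not contained in the augmented base locus of $\cP_j$. The left side of \eqref{restr} is thus the dimension of $U_m^\alpha(\cG)|_\cH$. Multiplication by the two sections places it between the dimensions of $U^0_{m-m_0}(0)|_\cH$ and $U^0_{m+m_0}(0)|_\cH$.

The graded linear series $U^0_\bullet(0)|_\cH$ is the increasing union of the restricted series of the $\cP_j$, whose volumes are $\cH\cdot\cP_j^n$. By Fujita approximation for graded linear series \cite[Theorem 3.5]{LM}, its volume is a limit and equals $\lim_j\cH\cdot\cP_j^n$. This proves \eqref{restr}.
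\end{proof}

\section{Proofs of the main theorems}

\subsection{The filtration of two families}\label{s:two}
Take two families as in Conjecture \ref{conj}, with $(X,\Delta)$ klt. Let $\delta$ be the CM degree of the second minus that of the first. No stability is assumed in this subsection.

We may assume that $\cX'_0$ is reduced. Indeed, take normalized base changes by a cover of sufficiently divisible degree $e$, totally ramified over $0$. The corrections to the CM degrees in \cite[Lemma 3.2]{H} are nonpositive and local on $C$. They cancel away from $0$, and over $0$ only the second family has one. So the new difference is at most $e\delta$. The fiber $(X,\Delta,L)$ is unchanged, and $f^\circ$ extends after the base change only if it did before.

Let $p\colon\cZ\to\cX$ and $q\colon\cZ\to\cX'$ be a common log resolution. Let $W\subset\cZ$ be the strict transform of $X$, and let $t$ be a uniformizer at $0$. After scaling the polarizations and twisting from $C$, we may assume that both are relatively very ample and that
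\[
q^*\cL'=p^*\cL+\Phi,\qquad \Phi\ge\cZ_0,
\]
with $\Phi$ supported on $\cZ_0$. Put $T=\ord_W\Phi$. The negativity lemma gives $\Phi\le T\cZ_0$.

We take sections over $\operatorname{Spec}\mathcal O_{C,0}$ and define
\[
\sF^\lambda R_m=\operatorname{Im}\bigl(H^0(\cX,m\cL)\cap t^\lambda H^0(\cX',m\cL')\to R_m\bigr).
\]
Up to a shift, this is Hattori's filtration. We have $m\le\chi_\sF\le mT$ on $R_m\setminus\{0\}$, and the upper bound is attained. Diagonalizing one lattice with respect to the other gives, for large $m$,
\[
w_\sF(m)=\deg\pi'_*(m\cL')-\deg\pi_*(m\cL)=b_0m^{n+1}+b_1m^n+O(m^{n-1}),
\]
where $\pi,\pi'$ are the maps to $C$.

Write $\Delta=\sum d_\Gamma\Gamma$. Let $\sF_\Gamma$ be the image of $\sF$ under restriction to $\Gamma$, and put $b_\Gamma=\lim w_{\sF_\Gamma}(m)/m^n$. Then \cite[Corollary 3.7]{H} states that
\begin{equation}\label{hat}
\frac V{n!}\,\delta\ge-2b_1+\bar Sb_0+\sum d_\Gamma b_\Gamma .
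\end{equation}

Near $X$, both $\cX$ and $X$ have rational singularities. So for large $m$ the fiber of $\pi_*(K_\cX+m\cL)$ at $0$ is $H^0(W,K_W+mL)$. Comparing the lattices of $K_\cX+m\cL$ and $K_{\cX'}+m\cL'$ defines a norm $\chi^+$ on this space in the same way. By Riemann--Roch its total weight is
\begin{equation}\label{wplus}
w^+(m)=b_0m^{n+1}-b_1m^n+O(m^{n-1}).
\end{equation}

\begin{lem}\label{ext}
There is a constant $C_0$ such that for all large $m$:
\begin{enumerate}
\item $\chi^+\ge\chi_{K_W,A_W}$ on $H^0(W,K_W+mL)$;
\item $\chi_\sF\ge\chi_{0,A}-C_0$ on $R_m$.
\end{enumerate}
\end{lem}

\begin{proof}
We treat both cases together. In case (1), take $0\ne s\in H^0(W,K_W+mL)$ and put
\[
\cG=K_\cZ+W,\qquad\cE=0,\qquad a(v)=v(s)+A_W(v).
\]
In case (2), fix $m_0$ with $m_0\cL-K_\cX-\cD$ relatively ample. Take $0\neq s\in R_{m+m_0}$ and put
\[
\cG=m_0\cL+\mathcal N,\qquad\cE=p^*(K_\cX+\cD+X)-K_\cZ-W+\mathcal N,\qquad a(v)=v(s)+A(v).
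\]
Here $\mathcal N\ge0$ is a fixed integral $p$-exceptional divisor such that $\cE\ge0$.

In both cases $\cE$ does not contain $W$, and $\cG-K_\cZ-W-\cE$ is relatively nef. The section $s$ gives a section $s'$ of $(\cG+m\cL)|_W$ with $a(v)=v(s')+A_W(v)-v(\cE|_W)$. Fix a rational number $\lambda$ with $0<\lambda<\inf(a+m\varphi)$.

\emph{Step 1. For some $l$, the base ideal $\mathfrak b$ of $\sF^{l\lambda/m}R_l$ satisfies}
\begin{equation}\label{mult}
\tfrac ml\,v(\mathfrak b)<a(v)\quad\text{\emph{for every nontrivial divisorial }}v.
\end{equation}
By \eqref{norm} there are $j$ and $\lambda'>\lambda$ with $a+m\varphi_j\ge\lambda'$. Let $(s_i)$ be an adapted basis of $R_j$. Apply this inequality to $cv$ for all $c\ge0$. By separation in $\RR^2$, there are $\theta_i\ge0$ with sum $1$ such that
\[
\tfrac mj\sum\theta_i\chi_\sF(s_i)\ge\lambda',\qquad\tfrac mj\sum\theta_iv(s_i)\le a(v).
\]
Some $s_i$ has $v(s_i)=0$, and $a(v)>0$. Moving a little weight to this $s_i$, we obtain
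\[
\tfrac mj\sum\theta_i\chi_\sF(s_i)\ge\lambda,\qquad\tfrac mj\sum\theta_iv(s_i)<a(v).
\]
The first condition cuts out a rational polytope that is independent of $v$, and the second holds at one of its vertices. For divisible $l$, each vertex gives a monomial $\prod s_i^{l\theta_i/j}\in\sF^{l\lambda/m}R_l$. This proves \eqref{mult}.

\emph{Step 2. The section $s'$ extends to $\tilde s\in H^0(\cZ,\cG+m\cL)$ with}
\begin{equation}\label{van}
\operatorname{div}\tilde s\ge\lfloor\lambda\rfloor\cZ_0-m\Phi .
\end{equation}
Let $\cZ'\to\cZ$ be a log resolution of $W+\cE$ and of the linear system
\[
H^0(\cX,l\cL)\cap t^{l\lambda/m}H^0(\cX',l\cL').
\]
Let $W'$ be the strict transform of $W$, and define $\cE'$ by $K_{\cZ'}+W'+\cE'=K_\cZ+W+\cE$. The moving part of the system is relatively nef and big. Its fixed part $\mathcal F$ does not contain $W'$, and it cuts out the divisor of $\mathfrak b$ on $W'$. Put $\mathcal B=\lfloor\cE'+\frac ml\mathcal F\rfloor$. Kawamata--Viehweg vanishing gives
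\[
H^1(\cZ',\cG+m\cL-\mathcal B-W')=0.
\]
By \eqref{mult}, $s'$ is a section of $(\cG+m\cL-\mathcal B)|_{W'}$, so it extends. The pushforward of $\frac ml\mathcal F$ to $\cZ$ is effective and is at least $\lambda\cZ_0-m\Phi$. Since $\cE\ge0$, this proves \eqref{van}.

\emph{Step 3.} In case (1), $\tilde s$ is a form with a pole along $W$ and residue $s$. So $t\tilde s$ is a section of $K_\cX+m\cL$ lifting $s$. As a section of $K_\cZ+m\cL'$, it vanishes to order at least $\lfloor\lambda\rfloor+1$ along each component of $\cX'_0$. For components other than $W$ this follows from \eqref{van}, and for $W$ it follows from $\lambda<mT$. As $\cX'_0$ is reduced, $\chi^+(s)>\lambda$.

In case (2), $\tilde s$ descends to a section of $(m+m_0)\cL$ on $\cX$ lifting $s$. By \eqref{van}, $\chi_\sF(s)\ge\lambda-C_1$ with $C_1$ depending only on $\mathcal N$. We take $C_0=C_1+m_0T$.
\end{proof}

Let $\Sigma=\{A\le C_0\}$. This is a compact set of valuations.

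\begin{lem}\label{shilov}
We have $\chi_\varphi(s)=\inf_{v\in\Sigma}(v(s)+m\varphi(v))$ for $s\in R_m$, and $\mu$ is supported on $\Sigma$.
\end{lem}

\begin{proof}
Apply Lemma \ref{ext}(2) to $s^k$. Since $\chi_\sF(s^k)\le k\chi_\varphi(s)$, there is $v_k$ with
\[
k\bigl(v_k(s)+m\varphi(v_k)-\chi_\varphi(s)\bigr)+A(v_k)\le C_0 .
\]
Both summands are nonnegative, which gives the first claim. If $h\ge0$ is continuous and vanishes on $\Sigma$, it follows that $\chi_{0,h}=\chi_\varphi$. Then $\int h\,d\mu=0$ by Lemma \ref{var}.
\end{proof}

\begin{prop}\label{key}
We have
\[
0\le\limsup_{m\to\infty}\frac{w_\varphi(m)-w_\sF(m)}{m^n}\le\frac V{n!}\bigl(\delta-M(\sF)\bigr).
\]
\end{prop}

\begin{proof}
For continuous $h\le A_W$, Lemma \ref{ext}(1) gives $w^+\ge w_{K_W,h}$. Apply Lemma \ref{var} and \eqref{wplus}, and take the supremum over $h$. This shows that the limit superior is at most
\[
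-2b_1-\frac1{n!}\Bigl(K_W\cdot\cP^n+V\int A_W\,d\mu\Bigr).
\]
For a $\QQ$-divisor $G$ on $W$ put $I(G)=G\cdot\cP^n-V\int v(G)\,d\mu$. The bound just found equals
\[
-2b_1+\bar Sb_0+\frac{I(\Delta_W)}{n!}-\frac V{n!}M(\sF).
\]
By \eqref{hat}, it remains to prove two facts about a prime divisor $\Gamma\subset W$. If $\Gamma$ is exceptional over $X$, then $I(\Gamma)=0$. Otherwise $I(\Gamma)\le n!\,b_\Gamma$.

Let $N$ bound $v(\Gamma)$ on $\Sigma$, and put $h(v)=-\min\{v(\Gamma),N\}$. By Lemma \ref{shilov}, $\chi_{\Gamma,h}$ induces $\chi_\varphi$ on the subspace $R_m\subset H^0(W,mL+\Gamma)$. By Lemma \ref{var}, the quotient norm has total weight $I(\Gamma)m^n/n!+o(m^n)$. If $\Gamma$ is exceptional, the quotient is zero.

Otherwise choose $s_0\in H^0(W,m_1L-\Gamma)$ not vanishing identically on $\Gamma$. The map $s\mapsto ss_0|_\Gamma$ embeds the quotient in $R_{m+m_1}|_\Gamma$. By Lemma \ref{ext}(2),
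\[
\chi_{\Gamma,h}(s)\le\chi_\varphi(ss_0)\le\chi_\sF(ss_0)+C_0 .
\]
The weights of $\sF_\Gamma$ are nonnegative. So the quotient has total weight at most $w_{\sF_\Gamma}(m+m_1)+O(m^{n-1})$, as required.
\end{proof}

\subsection{The case of equality}\label{s:eq}

\begin{prop}\label{fin}
If $w_\varphi(m)-w_\sF(m)=o(m^n)$, then $\sF$ is equivalent to a rational divisorial filtration $\hat\sF\supset\sF$.
\end{prop}

\begin{proof}
\emph{Step 1. Integrality.} Fix $0\ne s\in R_k$ and $\tau\in\RR$. Put
\[
g(v)=v(s)+k\varphi(v),\qquad h=\min\{g,\tau\},\qquad h_j(v)=\min\{v(s)+k\varphi_j(v),\tau\}.
\]
We claim that
\begin{equation}\label{toep}
w_{0,h}(m)-w_\varphi(m)=\frac{Vm^n}{n!}\int h\,d\mu+o(m^n).
\end{equation}
The continuous functions $h_j$ increase to $h$, so Lemma \ref{var} gives the lower bound. For the upper bound, note that $h\le h_j+k(\varphi-\varphi_j)$. Hence
\begin{align*}
w_{0,h}(m)&\le w_{-kL,\,h_j-k\varphi_j}(m+k)\\
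&=w_\varphi(m+k)+\frac{m^n}{n!}\Bigl(V\int h_j\,d\mu-k\,\cP_j\cdot\cP^n\Bigr)+o(m^n).
\end{align*}
By the hypothesis, $w_\varphi(m+k)-w_\varphi(m)=k\cP^{n+1}m^n/n!+o(m^n)$. Moreover $\cP_j\cdot\cP^n\ge\cP_j^{n+1}\to\cP^{n+1}$. This proves \eqref{toep}.

Now $\chi_{0,h}(f)=\min\{\chi_\varphi(sf),\chi_\varphi(f)+\tau\}$ for $f\in R_m$. Replacing $\chi_\varphi$ by $\chi_\sF$ here lowers the total weight by at most
\[
(w_\varphi-w_\sF)(m+k)+(w_\varphi-w_\sF)(m)=o(m^n).
\]
In a common adapted basis, the new total weight is $\sum_i\min\{\lambda'_i,\lambda_i+\tau\}$ with integers $\lambda_i,\lambda'_i$. This is affine in $\tau$ between consecutive integers. By \eqref{toep}, so is $\int\min\{g,\tau\}\,d\mu$. Therefore $g\in\ZZ$ almost everywhere.

Let $s$ run over a basis of $R_1$ and take the minimum. This gives $\varphi\in\ZZ$ almost everywhere. Hence $v(s)\in\ZZ$ almost everywhere, for each $s$. This is a closed condition on $\Sigma$. So every valuation in $\Omega=\operatorname{supp}\mu$ is $\ZZ$-valued.

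\emph{Step 2. Finiteness.} Let $v\in\Omega$ be nontrivial. If its center on a smooth birational model has codimension at least two, blow up the center and resolve. This lowers the log discrepancy by at least $1$, because $v$ is $\ZZ$-valued. As $A_W(v)<\infty$, the process stops. Thus $v=e\ord_E$ with $e\in\ZZ_{>0}$.

The set $\{v'\in\Omega:v'(E)>e-1\}$ is an open neighborhood of $v$ in $\Omega$. Its members satisfy $v'(E)\ge e$, so $v'(s)\ge v(s)$ for all sections $s$. For the trivial valuation, $\Omega$ itself is such a neighborhood. Consequently, on any compact subset of $\Omega$, the minimum of $v(s)$ is attained on a finite set independent of $s$. Apply this to the finitely many compact sets $\Omega\cap\{\varphi\le c\}$ with $c\in\ZZ$. It follows that
\[
\hat\chi(s)=\min_{v\in\Omega}\bigl(v(s)+m\lceil\varphi(v)\rceil\bigr)
\]
defines a rational divisorial filtration $\hat\sF\supset\sF$.

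\emph{Step 3. Equivalence.} The functions $\hat\varphi_k$ of $\hat\sF$ satisfy $\hat\varphi_k\le\lceil\varphi\rceil=\varphi$ almost everywhere. The energy $\psi\mapsto(L+\psi)^{n+1}$ is concave where $L+\psi$ is nef, by the Hodge index theorem. So for $i\le j$,
\[
\hat\cP_k^{n+1}-\cP_j^{n+1}\le(n+1)(\hat\varphi_k-\varphi_j)\cdot\cP_j^n\le(n+1)(\hat\varphi_k-\varphi_i)\cdot\cP_j^n .
\]
Letting $j\to\infty$ and then $i\to\infty$, we get
\[
\hat\cP_k^{n+1}-\cP^{n+1}\le(n+1)V\int(\hat\varphi_k-\varphi)\,d\mu\le0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{key} and Theorem \ref{BJ}(3), we have $\delta\ge M(\sF)\ge0$. Suppose that $\delta=0$. Then Proposition \ref{fin} applies, and $M(\hat\sF)=M(\sF)=0$. It remains to show that $f^\circ$ extends if $\hat\sF$ is trivial.

In that case $\varphi$ is constant on divisorial valuations, with value $T$. So
\[
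\cL'^{n+1}-\cL^{n+1}=\cP^{n+1}=(n+1)VT.
\]
For the effective divisor $\Psi=T\cZ_0-\Phi$, this says $\sum_{i=0}^n\Psi\cdot\cL^i\cdot\cL'^{n-i}=0$. Hence $\Psi\cdot\cL'^n=0$, so $\Psi$ is $q$-exceptional. It is also $q$-nef, so $\Psi=0$ by the negativity lemma. Thus $\cX$ and $\cX'$ are ample models of the same divisor over $C$.
\end{proof}

\subsection{CM minimization for surfaces}\label{s:surf}
In this subsection $(X,\Delta)$ is a klt surface pair, and $S\to X$ is a sufficiently high resolution.

Let $Z\subset S$ be a connected negative definite reduced curve. Its \emph{fundamental cycle} is the least integral divisor $F\ge Z$ supported on $Z$ with $F\cdot E\le0$ for all $E\subset Z$. We call $Z$ \emph{rational} if $(K_S+F)\cdot F<0$. By Artin \cite{A1,A2}, disjoint curves of this kind can be contracted to rational singularities of a projective surface. Connected exceptional curves of $S\to X$ are rational. With the Nakai--Moishezon criterion, this gives the following statement.

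\begin{itemize}
\item[$(*)$] A nef and big $\QQ$-divisor $P$ on $S$ is semiample if every connected component of its null locus $\bigcup_{P\cdot E=0}E$ is rational.
\end{itemize}

\subsubsection{Paths of nef divisors}

\begin{de}
A \emph{path} is a continuous piecewise affine family $(\Theta_\lambda)_{0\le\lambda\le T}$ of effective $\RR$-divisors on $S$. We require that $\Theta_0=0$, that each coefficient is convex in $\lambda$, and that $P_\lambda=L-\Theta_\lambda$ is nef. The path is \emph{rational} if its breakpoints, including $T$, and its values there are rational. We put
\[
\Lambda_\lambda=K_X+\Delta+\sum_{E\subset\operatorname{Supp}\Theta_\lambda}A(E)E,\qquad
\cM(\Theta)=\int_0^T\bigl(2\Lambda_\lambda\cdot P_\lambda+\bar SP_\lambda^2\bigr)\,d\lambda .
\]
\end{de}

Convexity gives $\Theta_\lambda\le\frac\lambda T\Theta_T$, so $P_\lambda$ is big for $\lambda<T$. We will use the following observation several times.
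\begin{itemize}
\item[$(**)$] If $0\le\Theta\le\Theta_T$, then nefness of $L-\Theta=P_T+(\Theta_T-\Theta)$ need only be checked on the components of $\Theta_T$.
\end{itemize}

Take a divisorial filtration with $c_i\ge0$, and let $T$ be the value of $\varphi$ at the trivial valuation. For each curve $E$ occurring among the $v_i$, put
\[
\theta_E(\lambda)=\max\{(\lambda-c_i)/q_i: v_i=q_i\ord_E,\ q_i>0\}.
\]
For $0\le\lambda\le T$, let $P_\lambda$ be the positive part in the Zariski decomposition of $L-\sum\theta_E(\lambda)_+E$. Then $\Theta_\lambda=L-P_\lambda$ is the least divisor $\Theta\ge\sum\theta_E(\lambda)_+E$ with $L-\Theta$ nef. By $(**)$, each of its coefficients is the value of a linear program with parameter $\lambda$. So $\Theta$ is a path, and it is rational if $T$ and the $c_i$ are rational. Nef and big divisors have asymptotic vanishing order zero, so
\begin{equation}\label{leg}
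\varphi(v)=\max_{0\le\lambda\le T}\bigl(\lambda-v(\Theta_\lambda)\bigr)\quad\text{for divisorial }v .
\end{equation}

Conversely, a rational path is the path of the rational divisorial filtration with
\[
\sF^\lambda R_m=H^0(S,\lfloor mP_{\lambda/m}\rfloor)\quad(0\le\lambda\le mT),\qquad\sF^\lambda R_m=0\quad(\lambda>mT).
\]
This filtration is finitely generated if $P_\lambda$ is semiample at every breakpoint, because the section ring of two semiample divisors is finitely generated.

\begin{lem}\label{formula}
If $\Theta$ is the path of a divisorial filtration $\sF$, then $\cM(\Theta)=V\,M(\sF)$.
\end{lem}

\begin{proof}
The integrand of $\cM$ vanishes where $\Theta_\lambda=0$, so we may shift and assume $c_i\ge1$. Choose a smooth model $Y$ such that the valuations of the components of $Y_0$ include the $v_i$. Adding a valuation $v$ to the list with constant $\varphi(v)$ does not change $\sF$. So we may write $Y_0=\sum m_iY_i$, where $Y_i$ corresponds to $v_i$ and $c_i=\varphi(v_i)$. Put
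\[
\mathcal B=L+\sum m_ic_iY_i,\qquad\mathcal K=K_X+\Delta+\sum m_iA(v_i)Y_i .
\]
By Theorem \ref{BJ}(2), $V\,M(\sF)=\mathcal K\cdot\cP^2+\bar S\cP^3/3$.

The $\cP_j$ form a Fujita approximation of $\mathcal B$. So $\cP^3=\vol(\mathcal B)$, and by \cite[Theorem A]{BFJ} the derivative of $\vol(\mathcal B+\epsilon\mathcal K)$ at $\epsilon=0$ is $3\mathcal K\cdot\cP^2$. Decomposing sections by their $\mathbb G_m$-weight gives
\[
\tfrac13\vol(\mathcal B+\epsilon\mathcal K)=\int_0^T\vol\Bigl(L+\epsilon(K_X+\Delta)-\sum_E\bigl(\theta_E(\lambda)-\epsilon A(E)\bigr)_+E\Bigr)d\lambda .
\]
At $\epsilon=0$ the integrand is $P_\lambda^2$. For almost every $\lambda$ its derivative there is
\[
2P_\lambda\cdot\Bigl(K_X+\Delta+\sum_{\theta_E(\lambda)>0}A(E)E\Bigr).
\]
This equals $2P_\lambda\cdot\Lambda_\lambda$, since $P_\lambda$ is orthogonal to the components of the negative part.
\end{proof}

\begin{lem}\label{nonneg}
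If $(X,\Delta,L)$ is K-semistable, then $\cM(\Theta)\ge0$ for every path.
\end{lem}

\begin{proof}
Choose rational numbers $0=\lambda_0<\dots<\lambda_N<T$. By $(**)$, nefness and convexity are finitely many rational linear conditions on tuples near $(\Theta_{\lambda_i})_i$ with the same supports. So there is a nearby rational tuple satisfying them. Interpolate it linearly and multiply by $1-\epsilon$, with $\epsilon>0$ rational.

For the resulting path, each $P_\lambda-\epsilon L$ is nef. So the null curves of $P_\lambda$ are exceptional over $X$. By $(*)$, its filtration is finitely generated. It has $\cM\ge0$ by Lemma \ref{formula} and Theorem \ref{BJ}(4). Now refine the partition and let $\epsilon\to0$. The paths converge to $\Theta$, and their supports eventually agree with that of $\Theta_\lambda$ for almost every $\lambda$. So their values of $\cM$ converge to $\cM(\Theta)$.
\end{proof}

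\subsubsection{Null curves of a minimizing path}

\begin{prop}\label{rat}
Suppose that $(X,\Delta,L)$ is K-semistable and that $\cM(\Theta)=0$. Then for every $\lambda<T$, each connected component of the null locus of $P_\lambda$ is rational.
\end{prop}

\begin{proof}
Let $Z_1$ be such a component. If $L\cdot Z_1=0$, it is exceptional over $X$ and hence rational. Otherwise let $\lambda_0\in(0,T)$ be the least parameter with $P_{\lambda_0}\cdot Z_1=0$. Let $Z\supset Z_1$ be the connected component of the null locus of $P_{\lambda_0}$, and let $F$ be its fundamental cycle. Connected subcurves of a rational curve configuration are rational, so it suffices to show that $Z$ is rational.

Let $0\le D_-\le D_+$ be the one-sided derivatives of $\Theta$ at $\lambda_0$. Nefness gives $D_-\cdot E\ge0\ge D_+\cdot E$ for $E\subset Z$. The choice of $\lambda_0$ gives $D_-\cdot Z_1>0$. Thus the effective divisor $D_+-D_-$ is nonpositive on every component of $Z$, and negative on one. Since $Z$ is connected, $D_+-D_-\ge2cF$ for some $c>0$. By negative definiteness, $D_-$ also has a component that meets $Z$ and is not contained in it.

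Let $B$ be the reduced support of $\Theta_\lambda$ for $\lambda$ slightly larger than $\lambda_0$. Let $\Lambda$ be the corresponding value of $\Lambda_\lambda$. We have shown that
\begin{equation}\label{meet}
B\ge Z,\qquad(B-Z)\cdot F>0 .
\end{equation}

Let $\gamma$ be the tent function with support $[\lambda_0-\epsilon^2,\lambda_0+\epsilon]$ and peak $\gamma(\lambda_0)=c\epsilon^2$. For small $\epsilon$, the family $\tilde\Theta=\Theta+\gamma F$ is a path. It is convex because the slope of $\gamma$ drops by less than $2c$ at $\lambda_0$. For nefness we use $(**)$. Subtracting $\gamma F$ does not lower the degree on any null curve of $P_{\lambda_0}$. The other components of $\Theta_T$ have positive degree near $\lambda_0$.

We compare the two integrands. To the left of $\lambda_0$, the divisor $P_\lambda$ changes by $O(\epsilon^2)$. The support gains only curves of $Z$, on which the new divisor has degree $O(\epsilon^2)$. So this interval contributes $O(\epsilon^4)$. To the right, the support is unchanged and $P_\lambda\cdot F=O(\epsilon)$. By Lemma \ref{nonneg},
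\[
0\le\cM(\tilde\Theta)-\cM(\Theta)=-c\epsilon^3\Lambda\cdot F+O(\epsilon^4).
\]
Hence $\Lambda\cdot F\le0$.

We have $\Lambda=K_S+B+\sum_{E\not\subset B}(1-A(E))E$. A curve $E$ with negative coefficient in this sum is exceptional over $X$. It satisfies $0\le P_\lambda\cdot E=-\Theta_\lambda\cdot E$, so it is disjoint from $B$. Therefore $(K_S+B)\cdot F\le0$. Since $(F-Z)\cdot F\le0$, \eqref{meet} gives
\[
(K_S+F)\cdot F\le(K_S+Z)\cdot F<(K_S+B)\cdot F\le0.\qedhere
\]
\end{proof}

\subsubsection{Proof of Theorem \ref{A}}
By Lemmas \ref{formula} and \ref{nonneg}, K-semistability implies the hypothesis of Theorem \ref{B}. This gives the inequality.

Suppose that $\delta=0$, and let $\Theta$ be the path of $\hat\sF$. Its endpoint is the integer $T=\ord_W\Phi$, by Theorem \ref{BJ}(1). So $\Theta$ is rational, and $\cM(\Theta)=0$. By Proposition \ref{rat} and $(*)$, $P_\lambda$ is semiample for rational $\lambda<T$.

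It remains to treat $P_T$. Put $\Xi=(T\cZ_0-\Phi)|_W$ and $\Xi'=(\cZ_0-W)|_W$. The definition of $\sF$ shows that a nonzero $s\in\sF^{m\lambda}R_m$ satisfies
\[
v(s)\ge m\bigl(v(\Xi)-(T-\lambda)v(\Xi')\bigr).
\]
Also $\sF^{mT}R_m$ has fixed part $m\Xi$ and free moving part, because $L-\Xi\sim q^*\cL'|_W$. Hence $\varphi(cv)=T-c\,v(\Xi)$ for every divisorial $v$ and small rational $c>0$. By Theorem \ref{BJ}(1) and \eqref{leg}, this is also $T-c\,v(\Theta_T)$. So $\Theta_T=\Xi$ on a common resolution, and $P_T$ is semiample.

Thus $\hat\sF$ is finitely generated and has $M=0$. If $(X,\Delta,L)$ is K-stable, then $\hat\sF$ is trivial, and $f^\circ$ extends by the proof of Theorem \ref{B}. \qed

\begin{cor}\label{sep}
Let $(X,\Delta,L)$ be a K-stable klt surface pair. In Conjecture \ref{conj}, suppose that the second family is also $\QQ$-Gorenstein, with a K-semistable klt special fiber. Then $f^\circ$ extends. Moreover $\Aut(X,\Delta,L)$ is finite.
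\end{cor}

\begin{proof}
For the first claim, apply Theorem \ref{A} in both directions. The linear algebraic group $\Aut(X,\Delta,L)$ contains no $\mathbb G_m$, by K-stability. If it contained $\mathbb G_a$, the action of $1/t$ on $X\times(\PP^1\setminus\{0\})$ would contradict the first claim.
\end{proof}

\subsection{Failure of CM minimization in higher dimensions}\label{s:ex}
We start with fresh notation. Let $n=d+1$ with $d\ge2$. Let $Q=(\PP^1)^d$, with coordinates $x_j$ and hyperplane classes $H_j$, and let $B$ be an elliptic curve.

The letter $J$ ranges over the nonempty proper subsets of $\{1,\dots,d\}$. Let $q_J(s,s')\in Q$ be the point with $x_j=s$ for $j\notin J$ and $x_j=s'$ for $j\in J$. Choose numbers $\gamma_J\in\CC^*$ and pairwise distinct points $b_J,b'_J\in B$. Choose a line bundle $N$ of degree $2$ on $B$ such that no $N-b_J-b'_J$ is torsion.

Let $X$ be the blow-up of $Q\times B$ at all the points
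\[
(q_J(0,\infty),b_J),\qquad(q_J(0,\gamma_J),b'_J).
\]
Let $E$ be the sum of the exceptional divisors, and put
\[
L=\sum r_jH_j+N-E,\qquad r_1=r+1,\quad r_2=\dots=r_d=r .
\]

If $r$ is at least twice the number of points, then $L$ is ample. This uses only that the points have distinct images in $Q$. Indeed, a curve in $Q\times B$ with positive $H_j$-degree has multiplicity at most that degree at each point, and a curve $\{q\}\times B$ contains at most one of the points. So $L-E$ is nef. As $L+(1-\epsilon)E$ is ample for small $\epsilon>0$, so is $L$.

\begin{thm}\label{stable}
If $r$ is large in terms of $d$, then $(X,L)$ is K-stable.
\end{thm}

\subsubsection{An inequality for convex functions}
Let $P=\prod[0,r_j]$, with center $o$. Let $e_J$ be the vertex whose nonzero coordinates are those in $J$. With $|\cdot|$ the $\ell^1$-norm, put
\[
\rho(u)=2\min\{1,\min_J|u-e_J|\},\qquad\Pi=\{(u,y):u\in P,\ 0\le y\le\rho(u)\}.
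\]
Then $\Pi$ is a lattice polytope. For $0\le y\le2$, the sets $P_y=\{\rho\ge y\}$ and $\partial_y=P_y\cap\partial P$ are symmetric about $o$. Define
\[
\sigma(f)=\int_0^2\!\!\int_{\partial_y}f+\int_P\bigl(f(u,\rho(u))-f(u,0)\bigr)\,du,\qquad a=\frac{\sigma(1)}{\vol\Pi}.
\]

\begin{lem}\label{cvx}
Let $r$ be large. If $f$ is continuous and convex on $\Pi$, and nondecreasing in $y$, then $\sigma(f)\ge a\int_\Pi f$. Equality holds only if $f$ is an affine function of $u$ alone.
\end{lem}

\begin{proof}
Implicit constants depend only on $d$. We have $a=(2d+o(1))/r$ as $r\to\infty$. The function $\kappa(y)=\vol\partial_y-a\vol P_y$ has mean zero and bounded oscillation, so $\kappa=O(1)$.

We first show that a convex function $\psi\ge0$ on $P_y$ with $\psi(o)=0$ satisfies
\begin{equation}\label{cone}
\int_{P_y}\psi\le\Bigl(\frac{r+1}{2(d+1)}+2^{d+1}\Bigr)\int_{\partial_y}\psi .
\end{equation}
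The cone from $o$ over $\partial_y$ accounts for the first term, by convexity along rays. What remains is the union of the cones $K_J$ over the facets $|u-e_J|=y/2$. Remove from $K_J$ its image under the homothety of ratio $1/2$ at $o$, and call the rest $K'_J$. By convexity, $\int_{K_J}\psi\le2\int_{K'_J}\psi$.

Reflect the coordinates so that $e_J=0$ and $P$ lies in the positive orthant. On $K'_J$ we have $|u_1-u_2|\le1$ and $u_i\le(r+1)/4+1$. So the segment through $u\in K'_J$ from $(0,u_1+u_2,u_3,\dots)$ to $(u_1+u_2,0,u_3,\dots)$ lies in $P_y$, and its endpoints lie in $\partial_y$. Bound $\psi(u)$ by the sum of the two endpoint values. On each such segment, the points of $K'_J$ have $u_1$ in an interval of length $1$. Hence $\int_{K'_J}\psi\le\int_{\partial_y}\psi$, which proves \eqref{cone}.

Now let $\psi_y$ be $f(\cdot,y)$ minus a supporting affine function at $o$. Let $\bar f(y)$ and $\bar\psi_y$ be the means of $f(\cdot,y)$ and $\psi_y$ over $P_2$. By central symmetry,
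\[
\int_{\partial_y}f-a\int_{P_y}f=\int_{\partial_y}\psi_y-a\int_{P_y}\psi_y-\kappa(y)\bar\psi_y+\kappa(y)\bar f(y).
\]
By \eqref{cone}, $\bar\psi_y=O(r^{1-d})\int_{\partial_y}\psi_y$. So the first three terms on the right add up to at least $(\frac1{d+1}-o(1))\int_{\partial_y}\psi_y$.

The function $\bar f$ is nondecreasing and $\int\kappa=0$. Hence $\int_0^2\kappa\bar f\ge-O(1)(\bar f(2)-\bar f(0))$. On the other hand, the last term of $\sigma(f)$ is at least $\vol P_2\cdot(\bar f(2)-\bar f(0))$. For large $r$ we obtain
\[
\sigma(f)-a\int_\Pi f\ge\frac1{2(d+1)}\int_0^2\!\!\int_{\partial_y}\psi_y+\bar f(2)-\bar f(0)\ge0 .
\]
If equality holds, then $f(\cdot,y)$ is affine for each $y$, and on $P_2$ it does not depend on $y$.
\end{proof}

\begin{lem}\label{EM}
For a continuous concave function $G$ on $\Pi$,
\[
\sum_{(u,i)\in m\Pi\cap\ZZ^n,\ i\ge1}G(u/m,i/m)\le m^n\int_\Pi G+\frac{m^{n-1}}2\sigma(G)+o(m^{n-1}).
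\]
\end{lem}

\begin{proof}
First include the points with $i=0$. Share each lattice point equally among the $2^n$ adjacent cubes of side $1/m$, and compare the sum with $m^n\int_\Pi G$ cube by cube. A cube contained in $\Pi$ contributes at most zero to the difference, by concavity. The other cubes contribute $m^{n-1}\int G\,d\sigma_m$, where the $\sigma_m$ are signed measures of bounded total variation.

For a polynomial, the cubes inside $\Pi$ contribute $O(m^{n-2})$. So the Euler--Maclaurin formula shows that $\sigma_m$ converges weakly to half the lattice measure of $\partial\Pi$. On the upper and lower facets of $\Pi$, that measure is $du$. Finally, removing the points with $i=0$ subtracts $m^{n-1}\int_PG(u,0)\,du+o(m^{n-1})$.
\end{proof}

\subsubsection{K-semistability}
Write a section $s\in R_m$ as $\sum x^uh_u$, with $u\in mP\cap\ZZ^d$ and $h_u\in H^0(B,mN)$. Suppose that $u$ is the unique exponent of $s$ minimizing $\zeta\cdot u$, for some $\zeta\in\RR^d$. Then $\epsilon^{-\zeta\cdot u}s(\epsilon^\zeta x)\to x^uh_u$ as $\epsilon\to0^+$. Semicontinuity of multiplicities gives the following.
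\begin{itemize}
\item[$(\dagger)$] Let $(q,b)$ be a blown-up point. If $\epsilon^{-\zeta}q$ tends to the torus-fixed point that corresponds to a vertex $e$ of $P$, then $\ord_bh_u\ge m-|u-me|$.
\end{itemize}

Fix $\xi\in\RR^d_{>0}$ with $\QQ$-linearly independent entries, and let $\nu(s)$ be the exponent of $s$ minimizing $\xi\cdot u$. We call $h_{\nu(s)}$ the \emph{initial coefficient} of $s$. By $(\dagger)$, the initial coefficients at $u$ lie in
\[
U_{m,u}=H^0\Bigl(B,\;mN-\sum_J(m-|u-me_J|)_+(b_J+b'_J)\Bigr).
\]
This space has dimension $m\rho(u/m)$. In particular, the non-torsion assumption gives
\begin{equation}\label{empty}
U_{m,me_J}=0 .
\end{equation}
The sum of these dimensions is
\[
2m\prod(mr_j+1)-2(2^d-2)\binom{m+d}{d+1},
\]
which equals $\dim R_m$ for large $m$. So every nonzero element of $U_{m,u}$ is then an initial coefficient. By Lemma \ref{EM} for $G=\pm1$, we have $\dim R_m=a_0m^n+a_1m^{n-1}+\cdots$ with $a_0=\vol\Pi$ and $a_1=\sigma(1)/2$.

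Let $\sF$ be the filtration of a normal ample test configuration. From now on $m$ is sufficiently divisible. If $w_\sF(m)=b_0m^{n+1}+b_1m^n+O(m^{n-1})$, then
\[
\DF=2(b_0a_1-b_1a_0)/a_0^2 .
\]
The initial coefficients of $\sF^\lambda R_m$ form subspaces $U^\lambda_{m,u}\subset U_{m,u}$. Let $\lambda_{u,1}\ge\lambda_{u,2}\ge\cdots$ be the jumping numbers of this filtration of $U_{m,u}$. Then $w_\sF(m)=\sum_{u,i}\lambda_{u,i}$.

Choose $b\in B$ that is not a base point of any nonzero $U^\lambda_{m,u}$. The valuation $\hat\nu(s)=(\nu(s),\ord_bh_{\nu(s)})$ has Okounkov body $\Pi$. Let $G$ be the concave transform of $\sF$. This is the least upper semicontinuous concave function on $\Pi$ with $G(\hat\nu(s)/m)\ge\chi_\sF(s)/m$ for all $s$. It is continuous because $\Pi$ is a polytope, and $b_0=\int_\Pi G$ by \cite[Theorem 1.11]{BC}. By the choice of $b$, the function $G(u,0)$ satisfies the same inequalities. So $G(u,y)\le G(u,0)$, and by concavity $G$ is nonincreasing in $y$.

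We claim that
\begin{equation}\label{jump}
\lambda_{u,1}\le mG(u/m,0),\qquad\lambda_{u,i}\le mG(u/m,i/m)\quad(i\ge2).
\end{equation}
The first inequality is clear. For the second, let $U=U^\lambda_{m,u}$ have dimension at least $i\ge2$. Since $B$ is elliptic, the moving part of $U$ has degree at least $i$. Fix a very ample series $U_0=U^{\lambda_0}_{m_0,0}=H^0(B,m_0N)$. The moving part of $U_0U^k$ embeds $B$ with degree at least $ki$. For large $l$, the series $(U_0U^k)^l$ therefore has dimension at least $lki$. So it contains a section of order at least $lki-1$ at $b$, and
\[
G\Bigl(\frac{ku}{m_0+km},\frac{ki-1/l}{m_0+km}\Bigr)\ge\frac{\lambda_0+k\lambda}{m_0+km}.
\]
Letting $l\to\infty$ and then $k\to\infty$ proves \eqref{jump}.

By uniform continuity, $\lambda_{u,1}\le mG(u/m,1/m)+o(m)$. So \eqref{jump} and Lemma \ref{EM} give $b_1\le\sigma(G)/2$. By Lemma \ref{cvx} for $f=-G$,
\[
a_0\DF\ge a\int_\Pi G-\sigma(G)\ge0 .
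\]

\subsubsection{Proof of Theorem \ref{stable}}
Suppose that $\DF=0$. By Lemma \ref{cvx}, $G=\ell(u)$ is affine. Let $\eta\in\RR^d$ be its gradient. If $\eta=0$, the Duistermaat--Heckman measure is a Dirac mass, and the test configuration is trivial \cite[Corollary B]{BHJ}. We assume $\eta\ne0$ and derive a contradiction.

Put $\ell_m(u)=m\ell(u/m)$. By symmetry, $\sum_{u,i}\ell_m(u)=m\ell(o)\dim R_m$ and $b_0=\ell(o)a_0$. As $\DF=0$, also $b_1=\ell(o)a_1$. Therefore
\begin{equation}\label{defect}
\sum_{u,i}\bigl(\ell_m(u)-\lambda_{u,i}\bigr)=O(m^d),
\end{equation}
and every term is nonnegative. The $\lambda_{u,i}$ are integers, so $\eta\in\ZZ^d$. Indeed, if $\eta_j\notin\ZZ$, then $\ell_m$ stays a fixed distance from $\ZZ$ at one of any two lattice points adjacent in direction $j$. The sum would then be at least a positive multiple of $m^{d+1}$.

\emph{Case 1. Some $\eta_j$ is positive.} The ratio $\eta_j/\xi_j$ is largest at a single index $j$. So for a suitable $c>0$, the function $\ell(u)-c\,\xi\cdot u$ attains its maximum on $P$ only at $e_{\{j\}}$. By the definition of $G$, this maximum equals
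\[
\sup_{m,\ 0\ne s\in R_m}\frac{\chi_\sF(s)-c\,\xi\cdot\nu(s)}m .
\]
The filtration is finitely generated. Each $s$ is a combination of monomials in the generators of weight at least $\chi_\sF(s)$, and one of these monomials has $\xi\cdot\nu\le\xi\cdot\nu(s)$. So the supremum is attained by a generator $s\in R_m$. Then $\nu(s)=me_{\{j\}}$, which contradicts \eqref{empty}.

\emph{Case 2. All entries of $\alpha=-\eta$ are nonnegative.} Put $z_j=1/x_j$, and regard sections as polynomials in $z$ of degree at most $mr_j$ in $z_j$. By \cite[Theorem 5.16]{BHJ}, $\min\ell$ is rational and $\chi_\sF\ge m\min\ell$ on $R_m$. We shift so that $\min\ell=0$. Then $\ell_m(\nu(s))$ is the $\alpha$-degree of the initial monomial of $s$, written in $z$. Call it $D(s)$. It is additive on products, and $0\le\chi_\sF\le D$.

We pass to the generic fiber over $B$. Let $k=\CC(B)$. The $k$-spans $\sF_k^\lambda=k\cdot\sF^\lambda R_m$ form a finitely generated filtration of $(Q_k,\sum r_jH_j)$. Its norm is still at most $D$. To see this, clear denominators using sections of $m'N$. These are elements of $R_{m'}$ that are constant in $z$, so they have $\chi_\sF=D=0$.

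The filtration $\sF_k$ has one jumping number $\lambda_u$ for each $u$. It satisfies $0\le\lambda_u\le\ell_m(u)$ and $\lambda_u\ge\lambda_{u,i}$ for all $i$. For fixed $K$ and large $m$, only $O(K^d)$ exponents have $\dim U_{m,u}<K$. So \eqref{defect} gives
\[
\sum_u\bigl(\ell_m(u)-\lambda_u\bigr)\le O(m^d)/K+O(K^dm).
\]
Since $d\ge2$ and $K$ is arbitrary, this sum is $o(m^d)$. Thus $\sF_k$ has $\DF=0$. The normalization of its test configuration has $\DF\le0$ \cite[Proposition 3.15]{BHJ}.

Over $\bar k\cong\CC$, a product of projective lines has a cscK metric in every ample class, so it is K-polystable \cite{BDL}. The normalization is therefore a product test configuration. Its norm is $v+mc$, where $v$ is a monomial valuation in suitable coordinates on the factors. This norm still lies between $0$ and $D$, because the bound by the additive function $D$ passes to the integral closure. Testing on a general section and on the polynomial $1$ shows that $c=0$ and that $v$ is centered in the chart with coordinates $z$. So $v$ is monomial in $z_j-c_j$, for some $c_j\in\bar k$, with weights $\beta_j\ge0$.

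From $v\le D$ we get $\beta_j\le\alpha_j$. Normalization preserves the leading term of the total weight, so $\sum\beta_jr_j=\sum\alpha_jr_j$. Hence $\beta=\alpha$. When $\alpha_j=0$ we may take $c_j=0$. When $\alpha_j>0$ we have $c_j\in k$, since $v$ is Galois invariant.

In fact $c_j\in\CC$. By finite generation, some $s\in R_m$ has $\chi_\sF(s)=m\max\ell$. As $v(s)\ge\chi_\sF(s)$, the polynomial $s$ is divisible by $(z_j-c_j)^{mr_j}$ whenever $\alpha_j>0$. So $H^0(B,mN)$ contains $h,hc_j,\dots,hc_j^{mr_j}$ for some $h\neq0$. This space has dimension $2m\le mr_j$, which forces $c_j$ to be constant.

We may therefore translate and assume that all $c_j=0$. This does not change initial terms. Fix $j$ with $\alpha_j>0$. The two blown-up points for $J=\{j\}$ have $x_i=0$ for $i\ne j$, and they have different values of $x_j$. So one of them, say $(q,b')$, has $x_j\ne\infty$.

Let $s$ satisfy $\nu(s)=u$ and $\chi_\sF(s)=\ell_m(u)$. Since $v(s)\ge\ell_m(u)$, every exponent $u'$ of $s$ satisfies $\alpha\cdot u'\le\alpha\cdot u$. So $u$ is the unique minimizer for $\zeta=\xi-c\alpha$, for every $c\ge0$. For large $c$ we have $\zeta_j<0$, and then $\epsilon^{-\zeta}q\to0$. By $(\dagger)$, $\ord_{b'}h_u\ge m-|u|$.

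For $|u|\le m/2$ we have $U_{m,u}=H^0(B,mN)$. It follows that at least $m/2$ of the numbers $\lambda_{u,i}$ are at most $\ell_m(u)-1$. The sum in \eqref{defect} is then at least a positive multiple of $m^{d+1}$, a contradiction. \qed

\subsubsection{Proof of Theorem \ref{C}}
Take the $\gamma_J$ pairwise distinct. Take the points $b_J,b'_J$ general, so that no nontrivial automorphism of the curve $B$ preserves their set.

Let $\cX$ be the blow-up of $Q\times B\times\PP^1$ along the disjoint sections
\[
t\mapsto(q_J(0,\infty),b_J),\qquad t\mapsto(q_J(t,\gamma_J),b'_J).
\]
For every $t\in\PP^1$ these points have distinct images in $Q$. So $\cX$ is a smooth polarized family with special fiber $(X,L)$.

Over $\mathbb A^1$, define $\cX'$ in the same way from the sections
\[
t\mapsto(q_J(0,\infty),b_J),\qquad t\mapsto(q_J(1,\gamma_J/t),b'_J).
\]
Glue it to $\cX|_{\PP^1\setminus\{0\}}$ by $x\mapsto x/t$. Inverting all coordinates turns $q_J(0,\infty)$ and $q_J(1,\infty)$ into $q_{J^c}(0,\infty)$ and $q_{J^c}(0,1)$. So both special fibers are K-stable by Theorem \ref{stable}.

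\emph{The CM degrees agree.} Each family is a blow-up of $B\times(S_1\times_{\PP^1}\dots\times_{\PP^1}S_d)$ along disjoint sections $s$, where the $S_j\to\PP^1$ are ruled surfaces. Use $H_j=-\frac12K_{S_j/\PP^1}$ to define the polarization, so that $H_j^2=0$. Let $s_j\subset S_j$ be the image of $s$. Then $H_j\cdot s=s_j^2/2$, and the normal bundle of $s$ has degree $\sum_js_j^2$. Hence the CM degree is a linear combination of the numbers $\sum_ss_j^2$, with coefficients depending only on $d$ and $r$.

Passing from $\cX$ to $\cX'$ performs an elementary transformation of each $S_j$ at $x_j=t=0$. This lowers $s_j^2$ by $1$ if $j\notin J$, and raises it by $1$ if $j\in J$. Exactly half of the sets $J$ contain $j$, so the CM degree is unchanged.

\emph{The special fibers are not isomorphic.} The exceptional divisors are their only subvarieties isomorphic to $\PP^{n-1}$. So an isomorphism of polarized manifolds descends to an automorphism of $Q\times B$. It induces the identity on $B$, by the choice of points. As $\Aut Q$ is affine, it comes from a single automorphism of $Q$. This automorphism preserves the first factor, since $r_1\ne r_j$ for $j\neq 1$. But the points over $b_{\{1\}}$ and $b'_{\{1\}}$ have different first coordinates in $\cX_0$, and the same first coordinate in $\cX'_0$. \qed

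\end{document}
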